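# Complete Asymptotic Expansions for Quantum Fluctuations in the Gross–Pitaevskii Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons on the three-dimensional torus in the Gross–Pitaevskii regime. The gas starts in its ground state and is driven by an arbitrary smooth external field. We approximate the exact many-body evolution in norm up to any prescribed inverse power of $N$. We deduce complete asymptotic expansions in $N^{-j}(\log N)^l$, with $N$-independent coefficients, for reduced density matrices tested against smooth observables. The same holds for all moments of the depletion, of collective fluctuations and of the interaction energy. We also expand the low-lying eigenvalues. The interaction is bounded, repulsive, radial and compactly supported, and it need not be small. The main tool is an expansion theorem for products of exact few-body resolvents, proved with a flow equation.

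## 1. Introduction and summary

The Gross–Pitaevskii equation is the first approximation to the motion of a dilute condensate, and Bogoliubov's theory of fluctuations is the second. Both have been derived from the many-body Schrödinger equation [ESY, BS, COS]. For mean-field interactions, the corresponding approximations are the first terms of a full asymptotic series [BPPS]. In the Gross–Pitaevskii regime the perturbation theory behind that series has no small parameter, because two excitations at distance $1/N$ interact strongly.

We prove that a complete expansion nevertheless exists. At each order only boundedly many particles collide, and we treat their collisions exactly.

### 1.1. Setup and notation

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. Throughout, $v\in L^\infty(\mathbb R^3)$ is nonzero, nonnegative, radial and compactly supported. The field $U\in C^\infty(\mathbb R\times\mathbb T^3)$ is real and vanishes for $t\le0$. On $L^2_s(\mathbb T^{3N})$ put
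$$H_N(t)=\sum_{j=1}^N\big(-\Delta_j+U(t,x_j)\big)+\sum_{i<j}V_N(x_i-x_j),\qquad V_N=N^2v(N\cdot).$$
Compactly supported functions of $Nx$ are always periodized.

Let $(-2\Delta+v)f=0$ on $\mathbb R^3$, with $f\to1$ at infinity. Put $w=1-f$ and $g=\int vf=8\pi\mathfrak a$. The condensate solves
$$i\partial_t\varphi=(-\Delta+U+g|\varphi|^2-g)\varphi,\qquad \varphi_t=1\quad(t\le0).\tag{1.1}$$
It is smooth for all times, by the $H^1$ theory of [Bo] and the energy bound. Fix $t_1>0$ and let $I=[-2,t_1]$.

On the bosonic Fock space $\mathcal F$ we write $\mathcal N=d\Gamma(1)$, $\mathcal K=d\Gamma(-\Delta)$ and $M=\mathcal N+1$. The vacuum is $\Omega$, and $\mathbf 1_N$ projects onto $N$ particles. The subspace $\mathcal F_+$ has no particles of momentum zero.

We use one known spectral result; see [BBCS, Theorem 1.1 and its proof] and [HST, Theorem 1 and the following remark]. Let $E_N$ be the ground state energy of $H_N(0)$ and $e(p)=\sqrt{|p|^4+2gp^2}$. Counting multiplicities, the $l$th eigenvalue of $H_N(0)-E_N$ converges to the $l$th eigenvalue of $\sum_{p\neq0}e(p)a_p^*a_p$ on $\mathcal F_+$. Moreover,
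$$E_N=4\pi\mathfrak a_N(N-1)+\frac12\sum_{p\in2\pi\mathbb Z^3\setminus0}\Big[e(p)-p^2-g+\frac{g^2}{2p^2}\Big]+o(1),\tag{1.2}$$
where $\mathfrak a_N\to\mathfrak a$ and
$$\frac{8\pi\mathfrak a_N}{N}=\min_{\int u=0}\int_{\mathbb T^3}\big(2|\nabla u|^2+V_N|1-u|^2\big).\tag{1.3}$$
If a limiting eigenvalue $\varepsilon$ has multiplicity $d$, we call the corresponding $d$ eigenvalues of $H_N(0)$ its *cluster*.

A sequence $F_N$ has a *complete expansion*, written
$$F_N\sim\sum_{j\ge j_0}N^{-j}P_j(\log N),\qquad j_0\in\mathbb Z,$$
if the $P_j$ are polynomials independent of $N$ and, for every $m$, the sum over $j\le m$ approximates $F_N$ up to $O(N^{-m-1/2})$.

### 1.2. Exact evolution to all orders

Call a one-particle operator *smooth* if it is the sum of a multiplication by a smooth function and an operator with a smooth kernel. Both may depend smoothly on $t$. Let $\mathfrak A$ be the algebra generated by
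$$\sum_jO_j,\qquad \sum_{i<j}\phi\big(N(x_i-x_j)\big),$$
where $O$ is smooth and $\phi$ is bounded, even and compactly supported. It contains the interaction energy and the depletion $\mathcal N_\perp(t)=\sum_j(1-|\varphi_t\rangle\langle\varphi_t|)_j$. Put
$$\mathcal X_{O,N}(t)=N^{-1/2}\sum_j\big(O_j-\langle\varphi_t,O\varphi_t\rangle\big).$$

**Theorem A.** *Let $v,U$ be as in Section 1.1. Let $i\partial_t\Psi_N=H_N(t)\Psi_N$, where $\Psi_N(0)$ is the normalized ground state of $H_N(0)$. For every $\mathcal O\in\mathfrak A$, the expectation $\langle\Psi_N(t),\mathcal O\Psi_N(t)\rangle$ has a complete expansion, uniformly for $t\in I$.*

*In particular, let $k\ge1$, let $O,O^1,\dots,O^k$ be smooth, and let $\gamma^{(k)}_{N,t}$ be the reduced density matrix of trace one. Then*
$$\operatorname{Tr}\big(O^1\otimes\dots\otimes O^k\,\gamma^{(k)}_{N,t}\big)\sim\prod_{i=1}^k\langle\varphi_t,O^i\varphi_t\rangle+\sum_{j\ge1}N^{-j}P_j(t,\log N).\tag{1.4}$$
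*For $Y=\mathcal N_\perp(t)^k$ and for $Y=\mathcal X_{O,N}(t)^{2k}$,*
$$\langle\Psi_N(t),Y\Psi_N(t)\rangle\sim c^Y(t)+\sum_{j\ge1}N^{-j}P^Y_j(t,\log N).\tag{1.5}$$
*All these statements also hold if the initial state is the normalized spectral projection of any cluster.*

Let $W(u)=e^{a^*(u)-a(u)}$ and $W_t=W(\sqrt N\varphi_t)$.

**Theorem B.** *Let $\Psi_N$ be as in Theorem A, and let $\mathbb U(t)$ be the Bogoliubov transformation of Section 3. For every $m$ there are $n_m,C_m$, scalars $z_N(t)$, and vectors $\xi_N(t)\in\mathcal F$ with at most $n_m$ particles, such that*
$$\sup_{t\in I}\big\|\Psi_N(t)-z_N(t)\mathbf 1_NW_t\mathbb U(t)\xi_N(t)\big\|\le C_mN^{-m}.$$
*The vector $\xi_N$ results from an $N$-independent number of steps of the recursion in Section 4. Each step requires only resolvents of boundedly many particles and a linear one-particle evolution.*

**Theorem C.** *Every symmetric polynomial in the eigenvalues of a cluster has a complete expansion. In particular, $E_N$ has one.*

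The three theorems are proved in Section 5.3.

### 1.3. Relation to earlier work

The Gross–Pitaevskii equation was derived by Erdős, Schlein and Yau [ESY]. Quantitative bounds were obtained in [BOS], and the optimal bound on the mean depletion in [BS]. Caraci, Oldenburg and Schlein [COS] constructed a quasi-free norm approximation with error $N^{-1/8}$.

Our starting point is the paper of Chueng, Zhu and Wang [CZW]. For prepared states on $\mathbb R^3$, they bound the third moment of the depletion and the sixth moment of $\mathcal X_{O,N}$. They also obtain an $N^{-5/4}$ approximation by an evolution that retains the interaction. They ask about higher moments, and about an analogue of the mean-field expansion of [BPPS]. Theorems A and B answer these questions on the torus, for the true ground state.

Expansions to every order are known for the mean-field dynamics [BPPS] and spectrum [BPS]. For the potentials $N^{3\beta-1}v(N^\beta x)$, norm approximations of arbitrary precision are known when $\beta<1/12$ [BPaPS]. For $\beta<1$, one correction beyond Bogoliubov theory was found for the ground state in [BLPR]. We treat $\beta=1$.

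At $\beta=1$, Caraci, Olgiati, Saint Aubin and Schlein [COSS] showed that $E_N$ contains the term
$$-64\pi\big(\tfrac{4\pi}3-\sqrt3\big)\mathfrak a^4N^{-1}\log N.$$
Logarithms therefore cannot be omitted in Theorem C. Their origin in the renormalization of few-body amplitudes was explained, without proofs, by Braaten and Nieto [BN].

### 1.4. Proof strategy and sources

We construct an approximate solution with an arbitrarily small residual, and conclude by unitarity. No a priori estimate on the exact evolution is needed. High energies are inverted by the exact few-body resolvent. Low energies are inverted by a Bogoliubov evolution.

The cutoffs are held fixed while $N$ runs through a dyadic block. On such a block, the nontrivial dependence on $N$ sits in finitely many types of few-body integrals, which we expand by a flow equation. Comparing overlapping blocks then removes the cutoffs from the coefficients.

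| Input | Source | Present argument |
|---|---|---|
| Flow equations for effective interactions | [Pol], [BMR] | Expansion of few-body amplitudes without smallness of $v$ |
| Completing the square in the interaction | [BFS] | Lemma 3.1 |
| Quadratic phase at high momenta; cubic correlations of range $N^{-1/2}$ | [BOS], [HST]; [COS] | An approximate inverse that can be iterated |
| Fourier integral for the number projection | [RS] | Expansion of the projection to all orders |
| Approximation on overlapping scales | [Ca] | Lemma 5.2 |

### 1.5. Plan of the paper

Section 2 expands the few-body amplitudes. Section 3 computes the fluctuation generator. Section 4 constructs the approximate solutions. Section 5 returns to $N$ particles and proves the theorems.

## 2. Few-body amplitudes

### 2.1. Blocks and words

Let $N_0$ be a large power of two and let $N_0\le N\le4N_0$. Put
$$L=N_0^{1/40},\qquad \Lambda=L^4.$$
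A quantity is *frozen* if it may depend on $N_0$ but not on $N$. Constants depend on neither. An error is *negligible* if it is $O(N^{-m})$ for every $m$.

Fix a smooth $0\le\theta\le1$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$. Put $g_N=N^3(vf)(N\cdot)$ and $\hat g=\widehat{vf}$. Define $\omega_\lambda$ on $\mathbb T^3$ by
$$\hat\omega_\lambda(p)=\hat g(p/N)\,\frac{1-\theta(|p|/\lambda)}{2p^2}.$$
On functions of $n$ variables, symmetric or not, let $\mathcal V=\sum_{i<j}V_N(x_i-x_j)$ and
$$R_\lambda=\lambda^2\theta(2\sqrt{\mathcal K}/\lambda),\qquad \mathcal R_\lambda=(\mathcal K+R_\lambda+\mathcal V)^{-1}.$$
The operator $R_\lambda$ is supported in $\mathcal K\le\lambda^2$, and $\mathcal K+R_\lambda\ge c(\mathcal K+\lambda^2)$.

A *word* is a function obtained from the number $1$ by finitely many of the following operations, called *letters*:

1. adding a variable, permuting variables, or integrating out a variable;
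2. multiplying by $e^{ip\cdot x_i}$, with frozen $p\in2\pi\mathbb Z^3$ and $|p|\le2\Lambda$;
3. multiplying by $\phi(N(x_i-x_j))$, with $i\ne j$ and $\phi$ fixed, bounded and compactly supported;
4. multiplying by $\omega_\Lambda(x_i-x_j)$, $i\ne j$, or by one of its first derivatives;
5. applying $\mathcal R_\Lambda$ in some of the variables.

The *type* of a word is its list of letters, without the values of the momenta. A word is *scalar* if no variable remains. Adjoints of letters are letters, so the inner product of two words is a scalar word. Each letter has norm at most $CN^2$ on $L^2$.

**Theorem 2.1.** *Fix a type of scalar word and $m\in\mathbb N$. There is $J$ such that every word of this type equals*
$$\sum_{|j|\le J}\sum_{0\le l\le J}c_{jl}N^j(\log N)^l+O(N^{-m}),$$
*with frozen coefficients $|c_{jl}|\le N_0^J$, uniformly in its momenta.*

For the proof we replace $\Lambda$ by a running scale $\lambda\in[\Lambda,\lambda_0N]$, where $\lambda_0$ is a large constant. Put $\delta=\lambda/N$ and
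$$G_\lambda=(\mathcal K+R_\lambda)^{-1},\qquad \mathsf T_\lambda=\mathcal V-\mathcal V\mathcal R_\lambda\mathcal V.$$
The resolvent identity gives
$$\mathcal R_\lambda=G_\lambda-G_\lambda\mathsf T_\lambda G_\lambda,\qquad \partial_\lambda\mathsf T_\lambda=-\mathsf T_\lambda(\partial_\lambda G_\lambda)\mathsf T_\lambda.\tag{2.1}$$
In the rest of this section we use $G_\lambda$ and $\mathsf T_\lambda$ as letters in place of $\mathcal R_\lambda$. The operator $\lambda\partial_\lambda G_\lambda$ is a Fourier multiplier $\lambda^{-2}\rho(p/\lambda)$, with $\rho$ smooth and supported in the unit ball. Thus differentiation in $\lambda$ involves only momenta of size at most $\lambda$.

### 2.2. Profiles

Let $p=(p_1,\dots,p_k)$ be a list of momenta. For a partition $\pi$ of its indices, let $Y_\pi$ be the subspace on which the momenta in each block sum to zero.

A *profile* $\mathsf a$ is a family of functions $\mathsf a_\pi(\delta,z)$, defined for $0<\delta\le\lambda_0$ and $z\in Y_\pi$ with $|z_i|\le2$. We require all $z$-derivatives to be continuous and $O(\delta^{-j_0})$, with one exponent $j_0$. For lattice momenta with $|p_i|\le2\lambda$ put
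$$[\mathsf a](\lambda,p)=\sum_\pi\lambda^{3|\pi|}\,1_{Y_\pi}(p)\,\mathsf a_\pi(\lambda/N,p/\lambda).$$

Let $\mu\in\frac14+\frac12\mathbb Z$. A profile has an *expansion to order $\mu$* if it is a finite sum of terms $\delta^j(\log\delta)^l\beta(z)$, with $j\in\mathbb Z$ and $\beta$ smooth, plus a remainder whose $z$-derivatives are all $O(\delta^\mu)$. It is *regular* if this holds for every $\mu$. A function of $(N,\lambda,p)$ is *regular* if, up to a negligible error, it is a finite sum of terms $N^r[\mathsf a]$ with $r\in\mathbb Z$ and $\mathsf a$ regular.

**Lemma 2.2.** *(i) Let $\rho$ be smooth on $(\mathbb R^3)^r$ and supported in $|\ell_i|\le2$. If $A$ is regular, then so is the contraction*
$$\lambda^{-3r}\sum_\ell\rho(\ell/\lambda)A(\lambda,p,\ell,-\ell).$$
*(ii) If $\mathsf b$ has an expansion to order $\mu$ and $k\in\mathbb Z$, then so does*
$$(\mathcal I_k\mathsf b)(\delta,z)=\int_\delta^{\lambda_0}(\delta'/\delta)^k\,\mathsf b(\delta',\delta z/\delta')\,\frac{d\delta'}{\delta'}.$$
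*In particular, integration $\int_\lambda^{\lambda_0N}d\lambda'/\lambda'$ preserves regular functions.*

*Proof.* (i) Form the graph whose vertices are the blocks of $\pi$ and whose edges are the $r$ pairs $(\ell_i,-\ell_i)$. Suppose it has $c$ components, and choose a spanning forest. The constraints are solvable exactly when $p$ sums to zero on each component. They then express the forest momenta as integer combinations of $p$ and of $r-|\pi|+c$ free momenta.

Poisson summation replaces the free sums by integrals. The error is negligible, because $\lambda\ge N_0^{1/10}$ and $j_0$ does not depend on the number of derivatives. The resulting power of $\lambda$ is $\lambda^{3c}$, as required. A component without external momenta contributes the factor $\lambda^3=N^3\delta^3$.

(ii) First let $\mathsf b=O(\delta^\mu)$. Subtract its Taylor terms $\mathsf b_\alpha(\delta)z^\alpha$ with $|\alpha|<\mu+k$. Each contributes
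$$\delta^{|\alpha|-k}z^\alpha\int_\delta^{\lambda_0}\delta'^{\,k-|\alpha|}\mathsf b_\alpha(\delta')\frac{d\delta'}{\delta'}=c_\alpha\delta^{|\alpha|-k}z^\alpha+O(\delta^\mu).$$
At the point $\delta z/\delta'$, the Taylor remainder and its $z$-derivatives are $O(\delta'^\mu(\delta/\delta')^q)$ with $q>\mu+k$. It contributes $O(\delta^\mu)$.

For $\mathsf b=\delta^j(\log\delta)^l\beta(z)$, expand $\beta$ to a high order $q$. The monomials are integrated explicitly. The remainder $\beta_q$ gives
$$\delta^j\int_{\delta/\lambda_0}^1u^{-j-k}(\log\delta-\log u)^l\beta_q(uz)\frac{du}u.$$
Extending this integral to $u=0$ costs $O(\delta^{q-k-1})$. ∎

### 2.3. The initial scale

**Lemma 2.3.** *Let $\lambda_0$ be large, depending on $v$ and $n$. Consider a scalar word in which each $\mathsf T$ acts on at most $n$ variables. At $\lambda=\lambda_0N$ it equals, up to a negligible error, a finite sum of terms $N^r1_{Y_\pi}(p)\beta(p/N)$ with fixed smooth $\beta$.*

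*Proof.* Rescale the torus to side $N$ and extract the powers of $N$. Then $G_\lambda$ becomes convolution with a fixed function $G_*$ on $\mathbb R^{3n}$. This function has all absolute moments, and $\|G_*\|_1=C_n\lambda_0^{-2}$. The factors $v,\phi,\omega,\nabla\omega$ become periodizations of fixed, bounded, rapidly decaying functions.

Choose $\lambda_0$ with $n^2\|v\|_\infty\|G_*\|_1\le\frac12$. Expand $\mathsf T=\sum_j\mathcal V(-G\mathcal V)^j$, and expand $\mathcal V$ into pairs. Each term is an integral over one position for every variable and over the displacements produced by $G_*$. The pair factors link the variables into connected components. There are finitely many possible component structures.

Translating a component gives a factor $N^3$ and its momentum constraint. The relative positions can be integrated along a spanning forest of pair factors. Hence the terms of Born order $j$, weighted by any fixed power of the relative positions and displacements, have total absolute integral at most $C(1+j)^C2^{-j}$.

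The corresponding integrals on $\mathbb R^3$ therefore sum to smooth functions of $p/N$. Periodization matters only when a relative position or a sum of displacements has size comparable to $N$. By the moment bound, this contribution is negligible. ∎

By Taylor's formula, these terms are regular as functions of $\lambda$, since $p/N=\delta z$.

### 2.4. The few-body scattering operator

Write $e_p=e^{ip\cdot x}$ on $\mathbb T^{3n}$ and $\tau_\lambda(p,q)=\lambda^{3n-2}\langle e_{-p},\mathsf T_\lambda e_q\rangle$.

**Lemma 2.4.** *Up to a negligible error, $\tau_\lambda=[\mathsf t]$. The profile $\mathsf t$ is regular, and all its $z$-derivatives are $O(\delta)$. Only partitions with $p_i$ and $q_i$ in the same block occur.*

*Proof. Bounds on the whole space.* Consider first the same operators on $\mathbb R^{3n}$. Dilation turns $\lambda^{-2}\mathsf T_\lambda$ into the operator formed with $\mathcal K+R_1$ and with the potentials $v_e=\delta^{-2}v(x_e/\delta)$. Here $x_e=x_i-x_j$ for $e=\{i,j\}$.

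For a set $\mathsf E$ of pairs, let $\mathcal V^{\mathsf E},\mathcal R^{\mathsf E},\mathsf T^{\mathsf E}$ contain only the potentials in $\mathsf E$. Sobolev's inequalities give
$$\|v_e^{1/2}u\|\le C\|u\|_{H^1},\qquad \|v_e^{1/2}u\|\le C\delta^{1/2}\|u\|_{H^2}.\tag{2.2}$$
Since $v\ge0$, the map $\mathcal R^{\mathsf E}:H^{-1}\to H^1$ is bounded uniformly in $\delta$. So are all its iterated commutators with the coordinates $x$, because the potentials commute with $x$.

For $e\in\mathsf E$ and $\mathsf E'=\mathsf E\setminus e$,
$$\mathsf T^{\mathsf E}-\mathsf T^{\mathsf E'}=(1-\mathcal V^{\mathsf E}\mathcal R^{\mathsf E})\,v_e\,(1-\mathcal R^{\mathsf E'}\mathcal V^{\mathsf E'}).$$
Commute powers of $x_e$ through the first factor. They are bounded on the support of $v_e$. By (2.2),
$$\big\|x_e^\alpha\operatorname{ad}_x^\beta(\mathsf T^{\mathsf E}-\mathsf T^{\mathsf E'})\big\|_{H^2\to H^{-2}}\le C_{\alpha\beta}\,\delta.$$
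Insert on both sides a smooth momentum cutoff equal to one on a large ball. The integral kernel of the difference is then bounded by $C_j\delta\langle x_e\rangle^{-j}\langle x-y\rangle^{-j}$ for every $j$.

The full operator is the sum over $\mathsf E$ of
$$\mathsf T_{[\mathsf E]}=\sum_{\mathsf E''\subset\mathsf E}(-1)^{|\mathsf E\setminus\mathsf E''|}\,\mathsf T^{\mathsf E''}.$$
For each $e\in\mathsf E$ this is a sum of the preceding differences. Its kernel therefore decays rapidly in $x-y$ and in all $x_e$, $e\in\mathsf E$. It is invariant under translation of each connected component of $\mathsf E$.

Its Fourier transform is thus a product of one factor $(2\pi)^3\delta_0$ per component, enforcing momentum conservation, and a smooth function with all derivatives $O(\delta)$. Let $\mathsf t_\pi$ be the sum of these functions over all $\mathsf E$ with components $\pi$. Measures of this form on different subspaces $Y_\pi$ are mutually singular, so the decomposition is unique.

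*Flow equation.* Integrate (2.1) on $\mathbb R^{3n}$ and compare components. This gives
$$\mathsf t_\pi(\delta,z)=(\lambda_0/\delta)^k\,\mathsf t_\pi(\lambda_0,\delta z/\lambda_0)+\mathcal I_k(\mathsf t\star\mathsf t)_\pi,\qquad k=3|\pi|-3n+2.\tag{2.3}$$
Here $\star$ is the contraction of Lemma 2.2(i) over the $n$ intermediate momenta, with integrals in place of the free sums.

The profile $\mathsf t=O(\delta)$ has an expansion to order $\frac34$. If it has one to order $\mu$, then $\mathsf t\star\mathsf t$ has one to order $\mu+\frac12$. By (2.3) and Lemma 2.2(ii), so does $\mathsf t$. Hence $\mathsf t$ is regular.

*Passage to the torus.* Counting lattice points in $Y_\pi$ gives
$$\sup_q\lambda^{-3n}\sum_{|p_i|\le2\lambda}\big|[\mathsf t](\lambda,p,q)\big|\le C\delta,\tag{2.4}$$
and the same bound with $p,q$ exchanged. On momenta $|p_i|\le2\lambda$, the matrix $\lambda^{2-3n}[\mathsf t]$ therefore has norm at most $C\lambda^2$. So does the torus operator $\mathsf T_\lambda$, since $0\le\mathsf T_\lambda\le\mathcal V\le C(\mathcal K+1)$.

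By Poisson summation, the first matrix solves the integrated form of (2.1) up to a negligible error. The two matrices agree at $\lambda_0N$ up to a negligible error, by the proof of Lemma 2.3. Gronwall's inequality in $\log\lambda$ loses only a fixed power of $N$. ∎

### 2.5. General words

*Proof of Theorem 2.1.* We show that every scalar word $A_\lambda(p)$ is regular. Call a letter $\mathsf T$ *open* if it acts directly on a plane wave in newly added variables, or if its output is directly integrated against a plane wave. Give weight one to $G$, to $\omega$ and its derivatives, and to an open $\mathsf T$. Give weight three to every other $\mathsf T$, and weight zero to the remaining letters. We use induction on the total weight.

Apply $\lambda\partial_\lambda$ by the product rule. There are four kinds of terms.

- The derivative of $\omega_\lambda(x_i-x_j)$ is $\lambda^{-2}\sum_\ell\rho_1(\ell/\lambda)\hat g(\ell/N)e^{i\ell\cdot(x_i-x_j)}$, with $\rho_1$ smooth and supported in $|\ell|\le2$. The letter is replaced by plane waves. The case of $\nabla\omega_\lambda$ is the same.
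- The derivative of $G_\lambda$ is $\lambda^{-2}\sum_\ell\rho(\ell/\lambda)|e_\ell\rangle\langle e_\ell|$. The letter is replaced by letters of weight zero.
- By (2.1), a $\mathsf T$ that is not open is replaced by two open ones.
- An open $\mathsf T$ reproduces $A_\lambda$, with the momenta on its open side contracted with $\tau_\lambda$.

The first three kinds are contractions of words of smaller weight. Lemmas 2.2 and 2.3 therefore give
$$A_\lambda=B_\lambda+\int_\lambda^{\lambda_0N}\tau_{\lambda'}\star A_{\lambda'}\,\frac{d\lambda'}{\lambda'},\tag{2.5}$$
with $B$ regular. Here $\star$ includes the sum over the open letters. This contraction creates no component without external momenta.

For each summand $N^r[\mathsf b]$ of $B$, solve the linear Volterra system
$$\mathsf a_\pi=\mathsf b_\pi+\mathcal I_{3|\pi|}(\mathsf t\star\mathsf a)_\pi.$$
The bound $\mathsf t=O(\delta)$ is integrable against $d\delta/\delta$. Gronwall's inequality thus bounds all $z$-derivatives of $\mathsf a$ by $O(\delta^{-j_0})$, with one $j_0$. The induction used for (2.3) shows that $\mathsf a$ is regular.

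The sum of the functions $N^r[\mathsf a]$ solves (2.5) up to a negligible error. By (2.4) and Gronwall's inequality in the supremum norm, it equals $A_\lambda$ up to a negligible error.

Finally set $\lambda=\Lambda$. The quantities $\Lambda$ and $p/\Lambda$ are frozen, and $\delta=\Lambda/N\le N^{-9/10}$. Expanding the profiles to a sufficiently high order proves the theorem. ∎

## 3. Correlation transformations and the fluctuation generator

From now on, Fock-space operators are estimated on vectors with at most $n$ particles, where $n$ is arbitrary but fixed. For time-dependent quantities in Sections 3 and 4, $X=O(\eta)$ means
$$\sup_{t\in I}\|(\Lambda^{-1}\partial_t)^jX\|\le C_j\eta\qquad\text{for all }j\ge0.$$
These bounds are stable under products. Besides the Hilbert norm we use
$$\|\xi\|_\pm=\|(1+\mathcal K/\Lambda^2)^{\pm1/2}\xi\|,$$
and we write $O_\pm$ for the corresponding bounds.

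Put $f_N=f(N\cdot)$, $w_N=w(N\cdot)$ and $\Phi(x,y)=\varphi(x)\varphi(y)$. On $\mathbb R^3$ one has $Nw_N=g_N*(8\pi|x|)^{-1}$. For $1\le\lambda\le N$ and $j=0,1$, the definition of $\omega_\lambda$ therefore gives
$$|\nabla^j\omega_\lambda(x)|\le\frac{C_m\langle\lambda x\rangle^{-m}}{(|x|+N^{-1})^{1+j}},\qquad |\omega_\lambda-Nw_N|\le C\lambda\ \text{ on }\operatorname{supp}V_N.\tag{3.1}$$

### 3.1. Removal of the condensate

Let $\mathcal H(t)$ be the second quantization of $H_N(t)$, with the same potential $V_N$ in all sectors. We work with
$$\widetilde{\mathcal H}=\mathcal H-g(\mathcal N-N)-\frac g{2N}(\mathcal N-N)^2.$$
It preserves the particle number and equals $H_N(t)$ in sector $N$. Put
$$\mathcal Z_0=a(\varphi)+a^*(\varphi),\qquad \mathcal Z=N^{-1/2}W_t^*(\mathcal N-N)W_t=\mathcal Z_0+N^{-1/2}\mathcal N.$$
Then $\mathbf 1_NW_t\mathcal Z=0$. Define
$$Q(b,c)=d\Gamma(b)+\tfrac12\int\big(c(x,y)a_x^*a_y^*+\text{h.c.}\big),$$
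$$h_0=-\Delta+U-g+2g|\varphi|^2,\qquad h_1=h_0-g|\varphi\rangle\langle\varphi|,\qquad \mathbb H_N=Q\big(h_1,(g_N(x-y)-g)\Phi\big),$$
$$X_{xy}=a_xa_y+\sqrt N\big(\varphi(x)a_y+\varphi(y)a_x\big)+Nw_N(x-y)\Phi(x,y).$$

**Lemma 3.1.** *With a real scalar $\mathfrak c_0(t)$,*
$$W_t^*(\widetilde{\mathcal H}-i\partial_t)W_t=\mathfrak c_0+\mathbb H_N+\tfrac12\int V_N(x-y)X_{xy}^*X_{xy}-2g\,d\Gamma(|\varphi|^2)+\mathcal E_0-i\partial_t,$$
*where*
$$\mathcal E_0=\sqrt N\big(a^*(r)+a(r)\big)-\tfrac g2(\mathcal Z^2-\mathcal Z_0^2),\qquad r=(g_N*|\varphi|^2-g|\varphi|^2)\varphi=O(N^{-2}).$$
*For $t\le0$, $\mathfrak c_0=\frac N2\int vf(2-f)-\frac g2$.*

*Proof.* We have $W_t^*a_xa_yW_t=Nf_N\Phi+X_{xy}$. Insert this into the interaction and use $NV_Nf_N=g_N$. The cross term gives the pair kernel $g_N\Phi$ and a linear term with coefficient $\sqrt N(g_N*|\varphi|^2)\varphi$. By (1.1), the one-body part and the time derivative give a linear term with coefficient $-\sqrt Ng|\varphi|^2\varphi$. The last term of $\widetilde{\mathcal H}$ becomes $-\frac g2\mathcal Z^2$.

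For $t\le0$ the scalars are $\frac N2\int vf^2$, $N\int vfw$, and $-\frac g2$ from normal ordering $\mathcal Z_0^2$. ∎

### 3.2. A frozen Bogoliubov transformation

Let $g^L$ have Fourier coefficients $g\theta(|p|/L)$. Put $c_L=(g^L(x-y)-g)\Phi$ and $\mathbb H_L=Q(h_1,c_L)$. For $t\le0$ the zero mode is absent from $\mathbb H_L$. The other modes are diagonalized by the squeezing transformation $\mathbb U_0$ with parameters
$$\nu^L_p=-\tfrac12\operatorname{artanh}\frac{g\theta(|p|/L)}{p^2+g}.$$
The resulting energies are $e_L(p)=\sqrt{(p^2+g)^2-g^2\theta(|p|/L)^2}$. They equal $e(p)$ for $|p|\le L$, and $e_L(p)\ge p^2$.

Let $b$ be the Fourier multiplier $e_L(p)-p^2-g$. It is bounded and supported in $|p|\le2L$. Put
$$h=h_0+b,\qquad \mathbb D(t)=d\Gamma(h).$$

**Lemma 3.2.** *There are frozen Bogoliubov unitaries $\mathbb U_L(t)$, equal to $\mathbb U_0$ for $t\le0$, with*
$$\mathbb U_L^*(\mathbb H_L-i\partial_t)\mathbb U_L=\mathbb D-i\partial_t+\inf\sigma(\mathbb H_L(0)).$$
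*Write $\mathbb U_L^*a_x\mathbb U_L=\int\big(\gamma(x,y)a_y+\sigma(x,y)a_y^*\big)dy$. Then $\gamma=O(1)$ in operator norm and $\sigma=O(1)$ in Hilbert–Schmidt norm. For every $s$, the kernels $\gamma-1$ and $\sigma$ are $O(L^{3/2})$ in the norm $\|\langle\nabla/L\rangle^s\cdot\|_{L^2(\mathbb T^6)}$.*

*Proof.* Let $\mathbb V(t)$ be the quadratic propagator of $\mathbb H_L-\inf\sigma(\mathbb H_L(0))$; see [LNS] for its construction. Let $u(t)$ be the propagator of $h$. Both start at time zero. Then $\mathbb U_L=\mathbb V\mathbb U_0\Gamma(u)^*$ satisfies the first identity, and
$$i\dot\gamma=h_1\gamma-\gamma h+c_L\bar\sigma,\qquad i\dot\sigma=h_1\sigma+\sigma h+c_L\bar\gamma.$$
The operators $h_1+\Delta$, $h+\Delta$ and $c_L$ are uniformly bounded, also in the stated Sobolev norms. In the equations for $\gamma-1$ and $\sigma$, the sources and initial values have size $L^{3/2}$. Gronwall's inequality gives the operator and Sobolev bounds. By the equations, each time derivative costs at most $L^2$. Since $\Lambda=L^4$, all required bounds with $j\ge1$ follow.

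It remains to bound $\|\sigma\|_{\rm HS}$. Let $\hat\omega^0=g\theta(|p|/L)/(2p^2+1)$ and $k_0=-\omega^0(x-y)\Phi$. For a function $\omega$ of $x-y$,
$$(\Delta_x+\Delta_y)(\omega\Phi)=2(\Delta\omega)\Phi+2\nabla\omega\cdot(\nabla_x-\nabla_y)\Phi+\omega(\Delta_x+\Delta_y)\Phi,\tag{3.2}$$
and $|(\nabla_x-\nabla_y)\Phi|\le C|x-y|$. Since $|\nabla^j\omega^0|\le C|x|^{-1-j}$, the kernel
$$k_1=h_1k_0+k_0\bar h_1+c_L-i\dot k_0$$
has bounded Hilbert–Schmidt norm. The difference $\sigma'=\sigma-k_0\bar\gamma$ solves
$$i\dot\sigma'=h_1\sigma'+\sigma'h+k_1\bar\gamma+k_0\bar c_L\sigma.$$
Its source and initial value are bounded in Hilbert–Schmidt norm. Hence so are $\sigma'$ and $\sigma$. ∎

### 3.3. The full generator

Put
$$k=-\omega_L(x-y)\Phi,\qquad B=\tfrac12\int\big(k(x,y)a_x^*a_y^*-\text{h.c.}\big),\qquad \mathbb U=e^B\mathbb U_L.$$
By (3.1), the Hilbert–Schmidt norm of $k$ and the $L^2$ norms of its rows are $O(L^{-1/2})$. Its $H^1$ norm is $O(\sqrt N)$.

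The transformed field $\tilde a_x=\mathbb U^*a_x\mathbb U$ has the kernels
$$\tilde\gamma=(\cosh k)\gamma+(\sinh k)\bar\sigma,\qquad \tilde\sigma=(\cosh k)\sigma+(\sinh k)\bar\gamma.$$
Lemma 3.2 and Sobolev's inequality give three consequences.

- The kernels $\tilde\gamma-1$ and $\tilde\sigma-k$ are $O(L^5)$ in $L^\infty$.
- The kernels $\tilde\gamma-1$ and $\tilde\sigma$ are $O(\sqrt N)$ in $H^1$.
- The map $\xi\mapsto(\tilde a_x\xi)_x\in L^2(\mathbb T^3;\mathcal F)$ is $O(1)$. In particular, $\mathbb U^*M^j\mathbb U=O(1)$ for every $j$.

Define maps into $L^2(\mathbb T^6;\mathcal F)$ by
$$D\xi=(V_N/2)^{1/2}a_xa_y\xi,\qquad S\xi=(NV_N/2)^{1/2}\big(\varphi(x)\tilde a_y+\varphi(y)\tilde a_x\big)\xi.$$
Then $D^*D=\mathcal V$ and $S=O(1)$. As in (2.2),
$$\|D\xi\|\le C\|\xi\|_{H^1}\le C\Lambda\|\xi\|_+,\qquad \|D\xi\|\le CN^{-1/2}\|\xi\|_{H^2}.\tag{3.3}$$
Let $\mathcal M=2g\int|\varphi(x)|^2\tilde a_x^*\tilde a_x$. Define the real scalar $\mathfrak c$ and the generator $\mathcal G$ by
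$$\mathfrak c=\mathfrak c_0+\langle\mathbb U\Omega,(\mathbb H_N-i\partial_t)\mathbb U\Omega\rangle,\qquad \mathbb U^*W_t^*(\widetilde{\mathcal H}-i\partial_t)W_t\mathbb U=\mathfrak c+\mathcal G-i\partial_t.\tag{3.4}$$

**Proposition 3.3.** *The generator changes the particle number by at most four, and*
$$\mathcal G=\mathbb D+(D+S)^*(D+S)-\mathcal M+\mathcal E.\tag{3.5}$$
*Here $\mathcal E=O(L^{-1/2})$ as a map from $\|\cdot\|_+$ to $\|\cdot\|_-$. In Hilbert norm, $\mathcal G-\mathcal K=O(N^2)$. For $t\le0$, both $\mathcal G$ and $\mathfrak c$ are constant, and $\mathfrak c=E_N+o(1)$.*

*Proof. Quadratic terms.* We compute modulo scalars. By (3.1) and (3.2),
$$[\mathcal K,B]=Q\big(0,-(g_N-g^L)\Phi+k'\big),\qquad k'=O(L^{-1/2})\text{ in }L^2.$$
The coefficients of $[\mathcal K,B]$ and of $\mathbb H_N-\mathcal K$ are uniformly bounded operators. Every further commutator with $B$ multiplies them by $k$ or $\bar k$. Hence
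$$e^{-B}(\mathbb H_N-i\partial_t)e^B=\mathbb H_L-i\partial_t+Q(b',c'),$$
with $b',c'=O(L^{-1/2})$ in Hilbert–Schmidt norm. Conjugation by $\mathbb U_L$ preserves this bound and turns $\mathbb H_L$ into $\mathbb D$. The omitted scalars sum to $\mathfrak c-\mathfrak c_0$.

*Interaction.* Put $\alpha_x=\tilde a_x-a_x$. This operator is $O(L^5)$, uniformly in $x$. Commuting $a_x$ to the right gives
$$(V_N/2)^{1/2}\,\mathbb U^*X_{xy}\mathbb U=D+S+S',$$
$$S'=(V_N/2)^{1/2}\big(\alpha_xa_y+\alpha_ya_x+\alpha_x\alpha_y+\tilde\sigma(y,x)+Nw_N\Phi\big).$$
By (3.1), the last two terms sum to $O(L^5)$ on the support of $V_N$. Since $\|V_N\|_1=C/N$, we get $S'=O(L^{10}N^{-1/2})=O(L^{-10})$. By (3.3), all terms containing $S'$ are $O(L^{-6})$ between the stated norms. Also $\mathbb U^*\mathcal E_0\mathbb U=O(N^{-1/2})$. This proves (3.5). The Hilbert-norm bound follows from $D=O(N)$.

*Scalar.* For $t\le0$, $\mathbb U$ is a squeezing transformation of the nonzero modes, with parameters
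$$\nu_p=\nu_p^L-\hat\omega_L(p)=-\frac{\hat g(p/N)}{2p^2}+O(|p|^{-4}).$$
Therefore
$$\mathfrak c-\mathfrak c_0=\sum_{p\ne0}\big[(p^2+g)\sinh^2\nu_p+\hat g(p/N)\sinh\nu_p\cosh\nu_p\big].$$
After adding $\hat g(p/N)^2/(4p^2)$, the summand is $O(|p|^{-4})$. By dominated convergence, the modified sum tends to the second term of (1.2).

In (1.3), write $1-u=f_N+(w_N-u)$ on the support of $V_N$. For real $u$, the functional becomes
$$\int V_Nf_N(2-f_N)+\int\big(2|\nabla u|^2-2V_Nf_Nu\big)+\int V_N(w_N-u)^2.$$
The middle term is minimized by $u=\omega_1/N$. The last term is nonnegative, and by (3.1) it is $O(N^{-3})$ for this $u$. Thus
$$4\pi\mathfrak a_NN=\frac N2\int vf(2-f)-\sum_{p\ne0}\frac{\hat g(p/N)^2}{4p^2}+O(N^{-1}).$$
Comparison with (1.2) gives $\mathfrak c=E_N+o(1)$. ∎

## 4. Approximate solutions of arbitrary precision

Write $R=R_\Lambda$ and $\mathcal R=\mathcal R_\Lambda$. Positivity of $\mathcal V$ gives
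$$\|\mathcal RF\|_+\le C\Lambda^{-2}\|F\|_-.\tag{4.1}$$
A vector is *low* if it is supported in $\mathcal K\le4\Lambda^2$.

### 4.1. The cubic corrector

Put $\mathcal C=-\mathcal RD^*S$.

**Lemma 4.1.** *If $\chi$ is low and $\chi=O(1)$, then $\mathcal C\chi=O(N^{-1/4})$ and*
$$(\mathcal G-i\partial_t)(1+\mathcal C)\chi=(\mathbb D-i\partial_t)\chi+O_-(L^{-1/2}).$$

*Proof.* We compare $\mathcal C$ with an explicit corrector of range $N^{-1/2}$. Let $\omega=\omega_{\sqrt N}$, so that $\|\omega\|_2\le CN^{-1/4}$, and put
$$\mathcal C_0\chi=-N^{-1/2}\int\omega(x-y)\varphi(x)\,a_x^*a_y^*\tilde a_y\chi.$$
In each sector this is a constant multiple of the symmetrization of $\omega(x-y)u$, where
$$u(x,y,Z)=N^{-1/2}\varphi(x)(\tilde a_y\chi)(Z).$$
Uniformly in $x$, the function $u$ is $O(N^{-1/2})$ in $L^2_{y,Z}$ and $O(1)$ in $H^1_{y,Z}$. The same holds for its $x$-derivatives. In particular $\mathcal C_0\chi=O(N^{-3/4})$.

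Every pair other than $\{x,y\}$ contains a variable from $Z$. Sobolev's inequality in that variable bounds its contribution to $D\mathcal C_0\chi$ by $C\|\omega\|_2$. For the pair $\{x,y\}$, (3.1) replaces $\omega/N$ by $w_N$ with error $O(N^{-1/2})$. Hence
$$D\mathcal C_0\chi=-w_NS\chi+O(N^{-1/4}).\tag{4.2}$$

With derivatives in all variables, and with $u'=(\nabla_x-\nabla_y)u$,
$$-\Delta(\omega u)=(-2\Delta\omega)u-\operatorname{div}(\omega\nabla u)-\operatorname{div}_x(\omega u')+\omega\operatorname{div}_xu'.$$
The last three terms are $O(N^{-1/4})$ in $H^{-1}$. Moreover $\|2\Delta\omega+g_N\|_{H^{-1}}\le CN^{1/4}$, while $u=O(N^{-1/2})$. Therefore
$$\mathcal K\mathcal C_0\chi=-D^*f_NS\chi+O(N^{-1/4})\quad\text{in }H^{-1}.$$
Together with (4.2), this gives $(\mathcal K+R+\mathcal V)\mathcal C_0\chi=-D^*S\chi+O(N^{-1/4})$ in $H^{-1}$. Applying $\mathcal R$ shows that $(\mathcal C-\mathcal C_0)\chi=O(N^{-1/4})$ in $H^1$. Thus $\mathcal C\chi=O(N^{-1/4})$, and (4.2) holds for $\mathcal C$.

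Now apply (3.5). The term $D^*S\chi$ cancels, because
$$(\mathcal K+\mathcal V)\mathcal C\chi=-D^*S\chi-R\mathcal C\chi.$$
The remaining terms of order one, apart from $(\mathbb D-i\partial_t)\chi$, are
$$(S^*S+S^*D\mathcal C-\mathcal M)\chi=(S^*f_NS-\mathcal M)\chi+O(N^{-1/4}).$$
Here $S^*f_NS-\mathcal M=\mathbb U^*d\Gamma(A)\mathbb U$, where
$$Au=(g_N*|\varphi|^2)u+\varphi\,g_N*(\bar\varphi u)-2g|\varphi|^2u.$$
The operator $A$ is $O(N^{-1})$ from $H^1$ to $L^2$, and $y\mapsto\tilde a_y\chi$ is $O(\sqrt N)$ in $H^1$. So this contribution is $O(N^{-1/2})$.

By (3.3), the terms containing $D\chi$ are $O_-(\Lambda^3N^{-1/2})$. By (4.1), $(1+\mathcal C)\chi=O_+(1)$, so the term with $\mathcal E$ is $O_-(L^{-1/2})$. All other terms, including $R\mathcal C\chi$, $D^*S\mathcal C\chi$ and $\partial_t(\mathcal C\chi)$, are $O_-(\Lambda^2N^{-1/4})=O_-(L^{-2})$. ∎

### 4.2. An approximate inverse

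Fix a limiting eigenvalue $\varepsilon$ of multiplicity $d$. Let $\Xi=(\Xi_1,\dots,\Xi_d)$ be an orthonormal occupation-number basis of its eigenspace in $\mathcal F_+$. The ground state corresponds to $\varepsilon=0$ and $\Xi=\Omega$. For large $L$, $\Xi$ also spans the kernel of $\mathbb D(0)-\varepsilon$ in $\mathcal F_+$, with a uniform gap.

We work with rows of $d$ vectors, on which $d\times d$ matrices act from the right. Put
$$\mathscr L=\mathcal G-\varepsilon-i\partial_t,\qquad \widetilde{\mathcal Z}=\mathbb U^*\mathcal Z\mathbb U.$$
For $t\le0$, $\widetilde{\mathcal Z}=\mathcal Z_0+O(N^{-1/2})$, and $\mathcal Z_0=a_0+a_0^*$ involves only momentum zero. Fix a smooth $\vartheta(t)$ equal to one for $t\le-1$ and to zero for $t\ge0$.

**Lemma 4.2.** *Let $F=O_-(\eta)$ be constant for $t\le-1$. There are a row $\xi'(t)$, constant for $t\le-1$, a constant row $\zeta'$ and a constant matrix $E'$, all $O(\eta)$, such that*
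$$\mathscr L\xi'-\vartheta\big(\Xi E'+\widetilde{\mathcal Z}\zeta'\big)=F+O_-(L^{-1/2}\eta).$$
*The error is also $O(N^2\eta)$ in Hilbert norm.*

*Proof.* By (3.3) and (3.5), $\mathscr L-\mathcal K-\mathcal V$ maps $O_+(1)$ to $O_-(\Lambda)$. Hence (4.1) gives
$$\mathscr L\mathcal RF=F-F^{\rm lo}+O_-(\Lambda^{-1}\eta),\qquad F^{\rm lo}=R\mathcal RF=O(\eta).$$
The row $F^{\rm lo}$ is supported in $\mathcal K\le\Lambda^2$.

The zero-mode occupation states are Hermite polynomials in $a_0+a_0^*$ applied to the vacuum. There is therefore a unique finite decomposition
$$F^{\rm lo}(-1)=\sum_j(a_0+a_0^*)^jF_j,\qquad F_j\in\mathcal F_+^{\,d}.$$
Put $\zeta'=-\sum_{j\ge1}(a_0+a_0^*)^{j-1}F_j$. Let $-\Xi E'$ be the projection of $F_0$ onto the span of $\Xi$. Using the reduced resolvent on $\mathcal F_+$, set
$$\chi_0=(\mathbb D(0)-\varepsilon)^{-1}(F_0+\Xi E').$$
Now solve
$$(\mathbb D-\varepsilon-i\partial_t)\chi=F^{\rm lo}+\vartheta\big(\Xi E'+(a_0+a_0^*)\zeta'\big),\qquad \chi(-1)=\chi_0.\tag{4.3}$$
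The solution is constant for $t\le-1$, so all its time derivatives vanish there. The derivatives $\partial_t^j\mathbb D$, $j\ge1$, are bounded. Differentiating (4.3) and using unitarity gives $\chi=O(\eta)$.

Let $\Theta=\theta(\sqrt{\mathcal K}/\Lambda)$. It fixes the right side of (4.3). Also $[\mathbb D,\Theta]=O(\Lambda^{-1})$, since $h$ is a Fourier multiplier plus a smooth potential. Thus $\Theta\chi$ is low and solves (4.3) up to $O(\Lambda^{-1}\eta)$. By Lemma 4.1,
$$\xi'=\mathcal RF+(1+\mathcal C)\Theta\chi$$
has the stated property. The Hilbert-norm bound follows from $\mathcal G-\mathcal K=O(N^2)$ and
$$\mathcal K\mathcal R=1-(R+\mathcal V)\mathcal R.\tag{4.4}$$
∎

### 4.3. The recursion

**Proposition 4.3.** *For every $m$ there are rows $\xi(t),\zeta$ with boundedly many particles and a matrix $E$ such that*
$$F:=\mathscr L\xi-\vartheta\big(\xi E+\widetilde{\mathcal Z}\zeta\big)=O(N^{-m}).\tag{4.5}$$
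*The row $\xi$ is $O(1)$, takes values in $D(\mathcal K)$, and is constant for $t\le-1$. Moreover $E=O(L^{-1/2})$, and $\xi-\Xi=O(L^{-1/2})$ for $t\le0$.*

*Proof.* Let $(\mathbb D-\varepsilon-i\partial_t)\Xi(t)=0$, with $\Xi(t)=\Xi$ for $t\le0$. Start from
$$\xi=(1+\mathcal C)\Theta\,\Xi(t),\qquad E=0,\qquad \zeta=0.$$
By Lemma 4.1, $F=O_-(L^{-1/2})$.

Suppose $F=O_-(\eta)$. Apply Lemma 4.2 and replace $(\xi,E,\zeta)$ by $(\xi-\xi',E-E',\zeta-\zeta')$. The new residual is the negative of the error in that lemma, plus
$$\vartheta\big[(\xi-\Xi)E'+\xi'(E-E')\big]=O(L^{-1/2}\eta).$$
It is therefore $O_-(L^{-1/2}\eta)$, and it is $O(N^2\eta)$ in Hilbert norm. Each step adds boundedly many particles. Since $L=N_0^{1/40}$, a number of steps depending only on $m$ suffices. ∎

### 4.4. Dependence on the particle number

Call a function $u(t,x_1,\dots,x_n)$ *expandable* if the following holds for every $m$. There are $J$ and a finite list of word types such that, on every large block, $u$ is within $CN^{-m}$ in $C^m(I;L^2)$ of a sum of at most $N_0^J$ terms
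$$c(t)N^j(\log N)^l\,\mathsf w,\qquad |j|,l\le J.$$
Here $\mathsf w$ is a word of a listed type, $c$ is frozen, and $\|c\|_{C^m}\le N_0^J$.

Call a Fock vector $\xi$ expandable if each $N^{n/2}\xi^{(n)}$ is. This convention accounts for all half-integer powers of $N$. By Theorem 2.1, an expandable scalar has approximants without words. This applies to inner products of expandable vectors, and to Fourier coefficients of expandable functions at momenta $|p_i|\le2\Lambda$.

**Proposition 4.4.** *Let $\Xi_a$ have $n_a$ particles. In Proposition 4.3, the quantities*
$$N^{n_a/2}\xi_a,\qquad N^{(n_a-1)/2}\zeta_a,\qquad N^{(n_a-n_b)/2}E_{ba}$$
*are expandable. So is $\mathfrak c(0)$.*

*Proof.* We check each operation in the recursion. A loss of a fixed power of $N$, or of finitely many time derivatives, is absorbed by increasing $m$.

*Kernels.* The functions $\varphi,U$ and the kernels $\gamma-1,\sigma$ are frozen. By smoothness and Lemma 3.2, truncating their Fourier series at $\Lambda=L^4$ gives negligible errors.

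The functions $\omega_L-\omega_\Lambda$ and $2\Delta\omega_L+g_N$ are trigonometric polynomials with frequencies at most $2\Lambda$. Their coefficients are frozen multiples of $\hat g(p/N)$, which we expand by Taylor's formula. The series for $\cosh k$ and $\sinh k$ can be truncated after $J$ terms with Hilbert–Schmidt error $O(L^{-J/2})$. Thus the map $\xi\mapsto\tilde a_x\xi$ and its adjoint are given, to any precision, by sums of products of letters.

*Generator.* Apart from $\mathcal K-i\partial_t$, each operator in Lemma 3.1 becomes a polynomial in $\tilde a,\tilde a^*$ whose coefficients are again of this kind. For the remaining term use
$$e^{-B}(\mathcal K-i\partial_t)e^B=\mathcal K-i\partial_t+\int_0^1e^{-sB}\big([\mathcal K,B]-i\dot B\big)e^{sB}\,ds,$$
formula (3.2) for $[\mathcal K,B]$, and the identity of Lemma 3.2. A half-integer power of $N$ occurs exactly in the terms that change the particle number by an odd amount. Hence $\mathfrak c-\mathfrak c_0$ is expandable, and the operators
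$$\mathcal G-\mathcal K,\qquad \mathcal C,\qquad \mathcal R,\qquad \sqrt N\widetilde{\mathcal Z}$$
preserve expandable vectors. The operator $\mathcal K$ acts only on low vectors and through (4.4).

*Low energies.* The row $F^{\rm lo}$ is a sum of polynomially many plane waves. By Theorem 2.1, its coefficients are frozen combinations of powers and logarithms of $N$, to any precision. The map $F^{\rm lo}\mapsto(\Theta\chi,E',\zeta')$ is linear and frozen, and it is polynomially bounded in each $C^m$. The components $\Theta\chi$ and $\Xi E'$ keep the parity of the particle number, while $\zeta'$ reverses it. This gives the stated powers, by induction on the steps. ∎

## 5. Physical observables

### 5.1. Projection onto $N$ particles

Put $\mathcal P_t=\mathbf 1_NW_t\mathbb U(t)$.

**Lemma 5.1.** *For $\eta\in D(M)$,*
$$\|\mathbf 1_NW_t\eta\|\le CN^{-1/4}\|M\eta\|.\tag{5.1}$$
*If $\xi,\xi'$ are expandable, then $\sqrt N\langle\mathcal P_t\xi,\mathcal P_t\xi'\rangle$ is expandable in the norm of $C(I)$. For the row in Proposition 4.3 and $t\le0$,*
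$$\sqrt{2\pi N}\,\langle\mathcal P_t\xi_a,\mathcal P_t\xi_b\rangle=\delta_{ab}+O(L^{-1/6}).\tag{5.2}$$

*Proof.* Fourier inversion gives
$$\sqrt N\,W_t^*\mathbf 1_NW_t=\frac1{2\pi}\int_{|s|\le\pi\sqrt N}e^{is\mathcal Z}ds.$$
Up to a phase, $e^{is\mathcal Z}=W(z\varphi)e^{is\mathcal N/\sqrt N}$, with $z=\sqrt N(e^{is/\sqrt N}-1)$ and $|z|\ge2|s|/\pi$. Repeated use of $[a(\varphi),W(z\varphi)]=zW(z\varphi)$ yields
$$|\langle\eta,e^{is\mathcal Z}\eta'\rangle|\le C_j\langle s\rangle^{-2j}\|M^j\eta\|\,\|M^j\eta'\|.$$
The case $j=1$ proves (5.1). For $\eta=\mathbb U\xi$ and $\eta'=\mathbb U\xi'$, the range $|s|>L^{1/12}$ is negligible.

Write $\widetilde{\mathcal Z}=\mathcal Z_L+\mathcal Y$, where
$$\mathcal Z_L=\mathbb U_L^*\mathcal Z_0\mathbb U_L=a(\varphi_L)+a^*(\varphi_L)$$
is frozen. The operator $\mathcal Y$ has degree at most two in the fields and is $O(L^{-1/2})$. Thus $\mathcal Y(s)=e^{-is\mathcal Z_L}\mathcal Ye^{is\mathcal Z_L}$ is a polynomial of degree at most two in $s$, of size $L^{-1/2}\langle s\rangle^2$. For $|s|\le L^{1/12}$, Duhamel's formula gives
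$$e^{is\widetilde{\mathcal Z}}\xi'=e^{is\mathcal Z_L}\sum_{j<J}(is)^j\int_{0\le u_1\le\dots\le u_j\le1}\mathcal Y(su_j)\cdots\mathcal Y(su_1)\xi'\,du+O\big(L^{-J/4}\|\xi'\|\big).$$

Use $e^{is\mathcal Z_L}=e^{-s^2\|\varphi_L\|^2/2}e^{isa^*(\varphi_L)}e^{isa(\varphi_L)}$. Between vectors with boundedly many particles, the last two exponentials are finite sums. We obtain a frozen Gaussian times a polynomial in $s$. The coefficient of $s^j$ is homogeneous of degree $j$ in $a(\varphi_L)$, $a^*(\varphi_L)$ and $\mathcal Y$. Each of these operators, multiplied by $N^{-1/2}$, preserves expandable vectors. Odd powers of $s$ integrate to zero, so only integer powers of $N$ remain.

For $t\le0$ take $J=1$ and use $\langle\Xi_a,e^{is\mathcal Z_0}\Xi_b\rangle=\delta_{ab}e^{-s^2/2}$. This gives (5.2). ∎

### 5.2. Removal of the blocks

**Lemma 5.2.** *Let $F_N$ be a sequence in a Banach space. Suppose that for every $m$ there are $J,C$ such that, on every large block, $F_N$ is within $CN^{-m}$ of a frozen linear combination of $N^j(\log N)^l$, with $|j|,l\le J$. Then $F_N$ has a complete expansion.*

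*Proof.* Let $Q_k$ be the approximant for $N_0=2^k$. Then $Q_{k+1}-Q_k=O(2^{-km})$ at the integers in $[2^{k+1},2^{k+2}]$. The functions $x^j(\log x)^l$ are linearly independent on some finite set of dyadic rationals in $[2,4]$. Substituting $N=2^kx$ shows that the coefficient of $N^j(\log N)^l$ in $Q_{k+1}-Q_k$ is $O(k^J2^{-k(m+j)})$.

For $j>-m$ the coefficients of $Q_k$ therefore converge. Replacing them by their limits costs $O(N^{-m}(\log N)^{2J})$ on the block. The terms with $j\le-m$ are $O(N^{-m}(\log N)^{2J+1})$. The limiting coefficients are determined by $F_N$, so they do not depend on $m$. ∎

### 5.3. Proof of the main theorems

Take $\xi$ from Proposition 4.3 and put $\psi(t)=(2\pi N)^{1/4}\mathcal P_t\xi(t)$. At fixed $N$, all transformation kernels lie in $H^2$. Hence $\psi$ is differentiable in $L^2$ and takes values in $H^2$. Since $\mathcal P_t\widetilde{\mathcal Z}=0$, (3.4) and (4.5) give
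$$(H_N(t)-i\partial_t)\psi=\psi\,(\mathfrak c+\varepsilon+\vartheta E)+O(N^{1-m}).\tag{5.3}$$
By (5.2), the Gram matrix of $\psi(-2)$ is $1+O(L^{-1/6})$.

*Proof of Theorem C.* Let $\Pi$ be the spectral projection of the cluster of $\varepsilon$. By Proposition 3.3 and the spectral result in Section 1.1, $H_N(0)-\mathfrak c(0)-\varepsilon$ has a uniformly bounded inverse on the range of $1-\Pi$.

At $t=-2$ the time derivative in (5.3) vanishes. Since $E=o(1)$, it follows that $(1-\Pi)\psi(-2)=O(N^{1-m})$. Thus $\Pi\psi(-2)$ is an almost orthonormal basis of the range of $\Pi$. In this basis $H_N(0)$ has the matrix
$$\mathfrak c(0)+\varepsilon+E+O(N^{1-m}).$$
By Proposition 4.4, the traces of the powers of $\mathfrak c(0)+\varepsilon+E$ are expandable; the factors $N^{(n_a-n_b)/2}$ cancel in a trace. Since $m$ is arbitrary, Lemma 5.2 applies to the power sums of the eigenvalues. These generate the symmetric polynomials. ∎

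*Proof of Theorem B.* Let $\mathcal U_N(t,s)$ be the propagator of $H_N$. By (5.3) and unitarity,
$$\mathcal U_N(t,-2)\Pi\psi(-2)=\psi(t)Z(t)+O(N^{1-m}),\qquad Z(t)=\exp\Big(-i\int_{-2}^t(\mathfrak c+\varepsilon+\vartheta E)\Big).\tag{5.4}$$
The matrix $Z(t)$ is a phase times $1+O(L^{-1/2})$. For $\varepsilon=0$, the left side is a scalar multiple of $\Psi_N(t)$, and the modulus of the scalar tends to one. Dividing by this scalar proves the theorem. ∎

*Proof of Theorem A.* By (5.4), the Gram matrix $\Gamma_t=\langle\psi(t),\psi(t)\rangle$ is $1+O(L^{-1/6})$ for all $t\in I$. Each $\mathcal O\in\mathfrak A$ has norm at most a fixed power of $N$. Its exact expectation in the evolution of $\Pi/d$ is therefore
$$d^{-1}\operatorname{tr}\big(\Gamma_t^{-1}\langle\psi(t),\mathcal O\psi(t)\rangle\big)+O(N^{C-m}),\tag{5.5}$$
with $C$ independent of $m$.

The second quantization of $\mathcal O$ commutes with $\mathbf 1_N$. Hence $\mathcal O\mathcal P_t=\mathcal P_t\widetilde{\mathcal O}$, where $\widetilde{\mathcal O}$ is obtained by replacing $a_x$ with $\tilde a_x+\sqrt N\varphi(x)$. By the proof of Proposition 4.4, $\widetilde{\mathcal O}$ preserves expandable vectors.

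By Lemma 5.1, both $\Gamma_t$ and $\langle\psi,\mathcal O\psi\rangle$ have expandable entries after conjugation by $\operatorname{diag}(N^{n_a/2})$. A finite geometric series approximates $\Gamma_t^{-1}$ to any precision. The exact expectation does not depend on the block, so Lemma 5.2 in $C(I)$ gives its complete expansion.

It remains to identify the leading terms. With $\tilde O=O-\langle\varphi,O\varphi\rangle$,
$$W_t^*\mathcal N_\perp W_t=\mathcal N_\perp,\qquad W_t^*\mathcal X_{O,N}W_t=a^*(\tilde O\varphi)+a(\tilde O^*\varphi)+N^{-1/2}d\Gamma(\tilde O).$$
Combine (5.1), (5.4) and $\|M^j\mathbb U\xi\|\le C_j$. All moments of $\mathcal N_\perp$ and $\mathcal X_{O,N}$ are then bounded uniformly in $N$. The expansion of a bounded sequence has no positive powers of $N$, and its term of order zero is constant. This proves (1.5).

Smooth operators form an algebra. Hence $N(N-1)\cdots(N-k+1)$ times the left side of (1.4) is the expectation of an element of $\mathfrak A$. The bound on the depletion implies $\gamma^{(k)}_{N,t}\to|\varphi_t\rangle\langle\varphi_t|^{\otimes k}$. This proves (1.4). ∎

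## 6. Discussion and outlook

The results give a description of the driven gas at every order in $1/N$, for macroscopic observables and for pair correlations at distance $1/N$. Repulsion enters the few-body analysis through the uniform resolvent bound in Lemma 2.4. This bound forces the rescaled scattering operator to vanish at low energy. The logarithms arise in Lemma 2.2(ii), when a product of lower-order terms has the same scaling as a Taylor coefficient of the amplitude.

The theorems establish the existence and form of the expansions. We have not evaluated the higher coefficients or bounded the degrees of the polynomials $P_j$, and we do not claim that the series converge. The constants depend on the order and on the time interval.

Our setting is the torus with a smoothly switched field, so the results of [CZW] on $\mathbb R^3$ are not special cases. Smooth switching is used in (4.3), where it bounds all time derivatives. Sudden quenches, confining traps on $\mathbb R^3$ and hard cores are not covered.
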